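# Secant lines and the isotropy index over the function field of a quadric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Scully's bound for the isotropy index of an anisotropic quadratic form over the function field of a quadric. One argument covers all forms in all characteristics. It uses Springer's theorem on odd-degree extensions and one Chern class computation on the Grassmannian of lines. It needs no Steenrod operations or motives. Karpenko's theorem on the first Witt index and the Karpenko–Merkurjev–Totaro bound follow along the way. So does a conjecture of Scully generalizing Hoffmann's separation theorem.

## 1. Introduction

Fields have arbitrary characteristic, and quadratic forms may be singular. The *isotropy index* $i_0(\varphi)$ is the largest dimension of a subspace on which $\varphi$ vanishes identically.

Throughout, $p$ and $q$ are anisotropic quadratic forms of dimension at least $2$ over a field $F$, defined on spaces $V$ and $W$. The polynomial $p$ is irreducible, since a linear factor would have a nontrivial zero. Let $F(p)$ be the function field of the quadric $P=\{p=0\}\subset\mathbb P(V)$, and let $i_1(p)=i_0(p_{F(p)})$. Put

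$$
i=i_0(q_{F(p)}),\qquad M=\dim q-i,\qquad N=\dim p-i_1(p).
$$

Then $N\ge1$. Let $2^s$ be the largest power of $2$ dividing $N$.

**Theorem 1.** *We have $i_1(p)\le 2^s$ and*

$$
i\ \le\ \max(\dim q-N-2^s,\ 2^s)\ \le\ \max(\dim q-\dim p,\ 2^s).
$$

### Previous results

The bound $i\le\max(\dim q-\dim p,2^s)$ is the main theorem of Scully's paper [S2, Theorem 1.3]. He proved it, together with the sharper middle bound, when $\operatorname{char}F\ne2$ and when $\operatorname{char}F=2$ and $q$ is quasilinear. The two cases have unrelated proofs.

In characteristic not $2$, the proof rests on three deep results:

- Karpenko's theorem $i_1(p)\le2^s$ [K1];
- the Karpenko–Merkurjev theorem [KM], which includes the implication $i>0\Rightarrow M\ge N$;
- Vishik's theorem on excellent connections in the motives of quadrics [V].

The first and third were proved with Steenrod operations. The quasilinear case rests on a structure theorem for the anisotropic part of $q_{F(p)}$. Scully later derived that case again from a stronger theorem on quasilinear forms [S4].

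Totaro [T] extended the Karpenko–Merkurjev theorem to all forms. The inequality $i_1(p)\le2^s$ was extended to characteristic $2$ in three separate cases, by Scully [S1], Primozic [P] and Karpenko [K2]. Primozic's Steenrod operations make the cycle-theoretic method available for nonsingular forms in characteristic $2$, and [K2] and [SZ] develop it for generically smooth quadrics.

### What is new

We prove the following statement directly. Theorem 1 follows from it by a few lines of arithmetic.

**Theorem 2.** *The binomial coefficient $\binom Mj$ is even for every integer $j\ge0$ with $M-i<j<N$.*

The proof uses none of the results above and has no case distinctions. A totally isotropic subspace of $q_{F(p)}$ gives a map of vector bundles on the space of secant lines of $P$. The form $q$ is isotropic wherever this map fails to be injective, which forces certain Chern classes to be even. On the tangent lines at the generic point of $P$, these classes are $\binom Mjh^j$, where $h$ is the hyperplane class. This proves Theorem 2 for $j<N-1$. Doubling both forms gives the last value of $j$.

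Besides simplifying the proof, this removes the hypotheses on $F$ and $q$ from Scully's theorem. It also proves the conjecture of [S3] (Corollary 7). That conjecture was known for quasilinear forms and in part for nonsingular forms; see [S4, §1]. To my knowledge, Theorem 2 and Corollary 7 are new in this generality. We do not reprove the finer structural results on quasilinear forms in [S2, S4].

### Sources of ideas

The condition in Theorem 2 is the classical Hopf–Stiefel condition for a nonsingular bilinear map $\mathbb R^i\times\mathbb R^N\to\mathbb R^M$. Our computation on tangent lines is modelled on Stiefel's characteristic class argument. Complements of quadrics were used as substitutes for real projective spaces by Shapiro–Szyjewski [SS] and Dugger–Isaksen [DI]. The use of pairs of points and their collisions is in the spirit of Rost's degree formula (see [EKM]). Related binomial coefficients arise from Steenrod operations in [S3]. Lemma 6 is a version of known results on Pfister multiples, due to Roussey, O'Shea, Zemková and Lorenz–Zemková (see [O, LZ]). We prove it from scratch.

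## 2. Tools

We use the following textbook facts. The first three are in [EKM, Corollary 18.5, Theorem 8.5, Lemma 7.15].

**(Q1)** *Springer's theorem.* An anisotropic form stays anisotropic over every finite extension of odd degree.

**(Q2)** *Witt decomposition.* Every form is an orthogonal sum of hyperbolic planes, a zero form and an anisotropic form.

**(Q3)** The isotropy index does not change under purely transcendental extensions.

**(Q4)** If $\alpha$ and $\beta$ are anisotropic over $k$, then $\alpha\perp t\beta$ is anisotropic over $k(t)$. Indeed, on nonzero polynomial vectors, $\alpha$ takes nonzero values of even degree and $t\beta$ takes values of odd degree.

Write $\operatorname{Ch}=\operatorname{CH}/2$ for Chow groups modulo $2$. We use the localization sequence, pull-backs for smooth varieties and field extensions, and Chern classes with the Whitney and projection formulas [F, §§1.8, 3.2, 8.3]. We also use duality on a Grassmannian $G$ of subspaces of a vector space [F, §§14.6–14.7]:

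**(G)** The ring $\operatorname{CH}(G)$ is generated by the Chern classes of the tautological bundle. It is a free abelian group of finite rank, and the pairing $(\alpha,\beta)\mapsto\deg(\alpha\beta)$ is unimodular.

Projective spaces parametrize one-dimensional subspaces, and $h=c_1(\mathcal O(1))$.

**Lemma 3.** *Let $G$ be a Grassmannian over a field $k$, and let $Z\subset G$ be an integral closed subscheme. If some anisotropic form $\psi$ over $k$ becomes isotropic over $k(Z)$, then $[Z]=0$ in $\operatorname{Ch}(G)$.*

*Proof.* There is a rational map from $Z$ to the projective quadric $Q=\{\psi=0\}$. Let $Z'\subset G\times Q$ be the closure of its graph. The projection $e\colon Z'\to G$ is proper, and $e_*[Z']=[Z]$. Since $Z'$ maps to $Q$, all its closed points have even degree by (Q1). Hence

$$
\deg(\alpha\cdot[Z])=\deg(e^*\alpha\cap[Z'])
$$

is even for every class $\alpha$ of codimension $\dim Z$. By (G), the class $[Z]$ is divisible by $2$. ∎

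**Lemma 4.** *Let $\varphi$ be a quadratic form on a $k$-space $T$, and let $\Omega=\{\varphi\ne0\}\subset\mathbb P(T)$. Then $h^j\ne0$ in $\operatorname{Ch}(\Omega)$ for $0\le j<\dim T-i_0(\varphi)$.*

*Proof.* By (Q2), $\varphi$ is the sum of $r$ hyperbolic planes, a zero form of dimension $d$ and an anisotropic form $\varphi_0$. Since $i_0(\varphi)\ge r+d$, we have $j<r+\dim\varphi_0$.

A hyperbolic plane represents every scalar. So, over the rational function field $k(t_1,\dots,t_r)$, the form $\varphi$ restricts on some subspace $T'$ to

$$
\psi=\varphi_0\perp\langle t_1,\dots,t_r\rangle .
$$

This form is anisotropic by (Q4). It suffices to show that $h^j$ has nonzero pull-back to $\Omega'=\{\psi\neq0\}\subset\mathbb P(T')$.

The kernel of $\operatorname{Ch}(\mathbb P(T'))\to\operatorname{Ch}(\Omega')$ is generated by classes of subvarieties of $\{\psi=0\}$. These classes vanish by Lemma 3. Finally, $h^j\ne0$ in $\operatorname{Ch}(\mathbb P(T'))$ because $j<\dim T'$. ∎

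## 3. Secant lines

**Proposition 5.** *The coefficient $\binom Mj$ is even for every integer $j\ge0$ with $M-i<j<N-1$.*

*Proof.* Put $K=F(p)$ and choose a totally isotropic subspace $U\subset W_K$ of dimension $i$. On some dense open subset $P^\circ\subset P$, it extends to a subbundle $\mathcal U\subset W\otimes\mathcal O_{P^\circ}$ on which $q$ vanishes identically.

**Step 1: a map of vector bundles.** Let $G=\operatorname{Gr}(2,V)$ be the Grassmannian of lines in $\mathbb P(V)$. Let $G^\circ\subset G$ be the open subset of lines that are not contained in $P$ and do not meet $P\setminus P^\circ$. Consider the incidence scheme

$$
D=\{(\ell,z)\in G^\circ\times P:\ z\in\ell\},
$$

with projections $\pi\colon D\to G^\circ$ and $\rho\colon D\to P^\circ$.

Inside the universal line over $G^\circ$, the scheme $D$ is cut out by a binary quadratic form that is nonzero on every fibre. So $\pi$ is finite and flat of degree $2$. It need not be separable. The sheaves

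$$
\mathcal A=\pi_*\mathcal O_D,\qquad
\mathcal L=\mathcal A/\mathcal O_{G^\circ},\qquad
\mathcal E=\pi_*\rho^*\mathcal U
$$

are therefore vector bundles of ranks $2$, $1$ and $2i$, and their formation commutes with base change. Moreover, $\mathcal E$ is a subbundle of $W\otimes\mathcal A$. Define

$$
f\colon\ \mathcal E\hookrightarrow W\otimes\mathcal A\longrightarrow W\otimes\mathcal L,
\qquad
\xi=[W\otimes\mathcal L]-[\mathcal E].
$$

The virtual bundle $\xi$ has rank $\dim q-2i=M-i$. Its total Chern class is $c(\xi)=c(W\otimes\mathcal L)/c(\mathcal E)$.

**Step 2: $c_j(\xi)=0$ in $\operatorname{Ch}(G^\circ)$.** Let $B\subset G^\circ$ be the closed set of points $g$ at which the map of fibres $f(g)$ is not injective. Take any $g\in B$, closed or not, with residue field $F(g)$. Inside $W\otimes\mathcal A(g)$ we have

$$
0\ne\ker f(g)=\mathcal E(g)\cap\bigl(W\otimes F(g)\bigr).
$$

The $\mathcal A(g)$-valued extension of $q$ vanishes on $\mathcal E(g)$. Hence $q$ is isotropic over $F(g)$. By Lemma 3, the closure of $g$ in $G$ has class zero in $\operatorname{Ch}(G)$. Thus every cycle supported on $B$ has class zero in $\operatorname{Ch}(G^\circ)$. By localization, the restriction

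$$
\operatorname{Ch}(G^\circ)\longrightarrow\operatorname{Ch}(G^\circ\setminus B)
$$

is injective. On $G^\circ\setminus B$, the class $\xi$ is represented by the vector bundle $\operatorname{coker}f$, which has rank $M-i<j$. So $c_j(\xi)=0$.

**Step 3: restriction to tangent lines.** Let $x\in V_K$ be a nonzero vector representing the generic point of $P$, so that $p(x)=0$. Let $x^\perp$ be its orthogonal space for the polar form $b$ of $p$. It contains $x$, since $b(x,x)=2p(x)=0$. Choose a decomposition $x^\perp=Kx\oplus T$ and put $\varphi=p_K|_T$. For $v\in T$,

$$
p(\lambda x+\mu v)=\mu^2\varphi(v). \tag{1}
$$

By (1), adding $Kx$ to a totally isotropic subspace of $T$ gives a totally isotropic subspace of $V_K$. Hence $i_0(\varphi)\le i_1(p)-1$. Also $\dim T\ge\dim p-2$. Therefore

$$
\dim T-i_0(\varphi)\ \ge\ N-1\ >\ j. \tag{2}
$$

Let $\Omega=\{\varphi\ne0\}\subset\mathbb P(T)$. For $[v]\in\Omega$, equation (1) shows that the line through $[x]$ and $[v]$ meets $P_K$ exactly in a double point at $[x]$. Since $[x]$ lies over $P^\circ$, these lines define a morphism

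$$
\gamma\colon\ \Omega\longrightarrow G^\circ_K\longrightarrow G^\circ .
$$

The affine parts $\{x+\mu v\}$ of these lines form the total space of $\mathcal O_\Omega(-1)$. The pull-back of $D$ is the first-order neighbourhood $\{\mu^2=0\}$ of the zero section. Consequently

$$
\gamma^*\mathcal A=\mathcal O\oplus\mathcal I,\qquad
\mathcal I^2=0,\qquad
\gamma^*\mathcal L\cong\mathcal I\cong\mathcal O(1).
$$

The sheaf $\gamma^*\mathcal E$ is a locally free $\gamma^*\mathcal A$-module. The zero section maps constantly to $[x]$, so the reduction of $\gamma^*\mathcal E$ modulo $\mathcal I$ is the trivial bundle $U\otimes_K\mathcal O$. Tensoring $0\to\mathcal I\to\gamma^*\mathcal A\to\mathcal O\to0$ with this module gives an exact sequence

$$
0\longrightarrow U\otimes_K\mathcal O(1)\longrightarrow\gamma^*\mathcal E\longrightarrow U\otimes_K\mathcal O\longrightarrow0 .
$$

By the Whitney formula,

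$$
\gamma^*c(\xi)=\frac{(1+h)^{\dim q}}{(1+h)^i}=(1+h)^M .
$$

Step 2 now gives $\binom Mj h^j=0$ in $\operatorname{Ch}(\Omega)$. But $h^j\ne0$ by (2) and Lemma 4. So $\binom Mj$ is even. ∎

## 4. Doubling

Over the rational function field $F'=F(t)$, put

$$
p'=p\perp(-t)p,\qquad q'=q\perp(-t)q .
$$

Both forms are anisotropic by (Q4).

**Lemma 6.** *We have $i_0(q'_{F'(p')})=2i$. In particular, taking $q=p$, we have $i_1(p')=2i_1(p)$.*

*Proof.* Let $n=\dim p$, and let $y$ and $z$ be two independent vectors of $n$ indeterminates. The affine quadric $p(y)=t\,p(z)$ over $F'$ has function field

$$
E=F(y,z),\qquad\text{with } t=p(y)/p(z).
$$

This field is purely transcendental over $F'(p')$. By (Q3), it suffices to prove $i_0(q'_E)=2i$.

*Lower bound.* The quadratic polynomial $p(y-Xz)\in E[X]$ has no root in $E$, since $p_E$ is anisotropic and $y,z$ are linearly independent. Adjoin a root $\theta$ to obtain a quadratic extension $E(\theta)$.

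The vector $\zeta=y-\theta z$ is a zero of $p$. The field $E(\theta)=F(\zeta,z,\theta)$ has transcendence degree $2n$ over $F$, so $F(\zeta)$ has transcendence degree at least $n-1$. Thus $\zeta$ is a generic zero of $p$, and $F(p)$ embeds in $E(\theta)$ over $F$. Hence $q_{E(\theta)}$ has a totally isotropic subspace $U'$ of dimension $i$. Its dimension over $E$ is $2i$.

Write $u\in U'$ uniquely as $v-\theta w$ with $v,w\in W_E$. The polynomial $q(v-Xw)$ has degree at most $2$ and vanishes at $\theta$. So it equals $c\,p(y-Xz)$ for some $c\in E$. Comparing coefficients gives $q(v)=c\,p(y)$ and $q(w)=c\,p(z)$, and hence $q(v)=t\,q(w)$. The injective $E$-linear map $u\mapsto(v,w)$ thus carries $U'$ onto a totally isotropic subspace of $q'_E$. Therefore $i_0(q'_E)\ge2i$.

*Upper bound.* Let $R$ be the localization of $F[y,z]$ at the prime ideal $(p(y))$. It is a discrete valuation ring with fraction field $E$ and uniformizer $t$. Its residue field $\kappa$ is purely transcendental over $F(p)$, so $i_0(q_\kappa)=i$.

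Let $Y\subset W_E\oplus W_E$ be totally isotropic for $q'_E$. The module $\Lambda=Y\cap(W_R\oplus W_R)$ is a direct summand of $W_R\oplus W_R$, because the quotient is torsion-free. So its reduction $\overline\Lambda\subset W_\kappa\oplus W_\kappa$ has dimension $\dim Y$.

For $(v,w)\in\Lambda$ we have $q(v)=t\,q(w)$, so $q(\bar v)=0$. If moreover $\bar v=0$, write $v=tv_1$. Then $q(w)=t\,q(v_1)$, so $q(\bar w)=0$. Thus the image and the kernel of the first projection $\overline\Lambda\to W_\kappa$ are both totally isotropic subspaces for $q_\kappa$. Therefore $\dim Y\le2i$. ∎

**Proof of Theorem 2.** By Lemma 6, passing from $(p,q)$ to $(p',q')$ replaces $(i,M,N)$ by $(2i,2M,2N)$. If $j\ge0$ and $M-i<j<N$, then

$$
2M-2i<2j<2N-1 .
$$

Proposition 5, applied to $(p',q')$, shows that $\binom{2M}{2j}$ is even. Since $(1+X)^{2M}\equiv(1+X^2)^M\pmod2$, so is $\binom Mj$. ∎

## 5. The bound

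**Proof of Theorem 1.** First,

$$
i>0\ \Longrightarrow\ M\ge N. \tag{3}
$$

Otherwise $j=M$ satisfies $M-i<j<N$, while $\binom MM=1$. This contradicts Theorem 2. The implication (3) is the Karpenko–Merkurjev–Totaro bound.

Next,

$$
i>2^s\ \Longrightarrow\ M\ge N+2^s. \tag{4}
$$

Otherwise (3) gives $M=N+e$ with $0\le e<2^s$. We have

$$
(1+X)^M\equiv(1+X^{2^s})^{N/2^s}(1+X)^e\pmod 2 .
$$

The coefficient of $X^{2^s}$ on the right is the odd number $N/2^s$. So $\binom Mj=\binom M{2^s}$ is odd for $j=M-2^s\ge0$. But $M-i<j<N$, again contradicting Theorem 2.

When $q=p$ we have $M=N$ and $i=i_1(p)$, so (4) gives $i_1(p)\le2^s$.

For general $q$, the implication (4) says that either $i\le2^s$ or

$$
i\ \le\ \dim q-N-2^s\ =\ \dim q-\dim p+\bigl(i_1(p)-2^s\bigr)\ \le\ \dim q-\dim p .
$$

This proves the theorem. ∎

Another choice of $j$ proves Scully's conjecture [S3, Conjecture 1.1], in the form stated for arbitrary forms in [S4, §1].

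**Corollary 7.** *Suppose $2^r<\dim p\le2^{r+1}$, and put $k=\dim q-2i$. Then $k\ge0$ and*

$$
\dim q=a\,2^{r+1}+\varepsilon
$$

*for integers $a\ge0$ and $\varepsilon$ with $|\varepsilon|\le k$. If $i>0$, then $a>0$.*

*Proof.* We have $N\ge2^r$. Otherwise $N<2^r$ and both numbers are multiples of $2^s$, so Theorem 1 gives $\dim p\le N+2^s\le2^r$.

Write $M=a2^r+j$ with $0\le j<2^r$. Since

$$
(1+X)^M\equiv(1+X^{2^r})^a(1+X)^j\pmod2,
$$

the coefficient $\binom Mj$ is odd. As $j<N$, Theorem 2 forces $0\le j\le M-i=k$. Therefore

$$
\dim q=2M-k=a\,2^{r+1}+(2j-k),\qquad |2j-k|\le k .
$$

If $i>0$, then $\dim q>k$, so $a>0$. ∎

## References

[DI] D. Dugger and D. Isaksen, *The Hopf condition for bilinear forms over arbitrary fields*, Ann. of Math. 165 (2007), 943–964.

[EKM] R. Elman, N. Karpenko and A. Merkurjev, *The Algebraic and Geometric Theory of Quadratic Forms*, AMS Colloquium Publications 56, 2008.

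[F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[K1] N. Karpenko, *On the first Witt index of quadratic forms*, Invent. Math. 153 (2003), 455–462.

[K2] N. Karpenko, *An ultimate proof of Hoffmann–Totaro's conjecture*, J. Eur. Math. Soc. 24 (2022), 4385–4398.

[KM] N. Karpenko and A. Merkurjev, *Essential dimension of quadrics*, Invent. Math. 153 (2003), 361–372.

[LZ] N. Lorenz and K. Zemková, *Isotropy indices of Pfister multiples in characteristic two*, arXiv:2401.12515.

[O] J. O'Shea, *Multiples of Pfister forms*, arXiv:1502.02543.

[P] E. Primozic, *Motivic Steenrod operations in characteristic $p$*, Forum Math. Sigma 8 (2020).

[S1] S. Scully, *Hoffmann's conjecture for totally singular forms of prime degree*, Algebra Number Theory 10 (2016), 1091–1132.

[S2] S. Scully, *A bound for the index of a quadratic form after scalar extension to the function field of a quadric*, J. Inst. Math. Jussieu 19 (2020); arXiv:1607.07529.

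[S3] S. Scully, *Hyperbolicity and near hyperbolicity of quadratic forms over function fields of quadrics*, Math. Ann. 372 (2018), 1437–1458.

[S4] S. Scully, *Extended Karpenko and Karpenko–Merkurjev theorems for quasilinear quadratic forms*, arXiv:2409.02059.

[SS] D. Shapiro and M. Szyjewski, *Product formulas for quadratic forms*, Bol. Soc. Mat. Mexicana 37 (1992).

[SZ] S. Scully and G. Zhu, *Rationality of cycles modulo 2 on products of generically smooth quadrics in characteristic 2*, arXiv:2510.22502.

[T] B. Totaro, *Birational geometry of quadrics in characteristic 2*, J. Algebraic Geom. 17 (2008), 577–597.

[V] A. Vishik, *Excellent connections in the motives of quadrics*, Ann. Sci. Éc. Norm. Supér. 44 (2011), 183–195.
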